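\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\setlist[enumerate]{label=(\alph*)}
\title[Lattice Gases with Non-Convex Flux]{On the Failure of the Entropy Solution as the Hydrodynamic Limit of Lattice Gases with Non-Convex Flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Under Euler scaling, the density of an attractive lattice gas converges to the entropy solution of a scalar conservation law. It is a long-standing problem to remove attractiveness once shocks have formed. We show that this is impossible for every flux that is neither convex nor concave. To any finite-range exclusion dynamics with Bernoulli invariant measures and such a flux, one can add symmetric finite-range moves, which change neither the invariant measures nor the flux, so that the density stays away from the entropy solution. We also give an explicit nearest-neighbor process with strictly positive rates whose hydrodynamic limit is an undercompressive shock. The proofs rest on a microscopic contraction of the relative entropy up to a shift, and we characterize the shocks for which it can be achieved with arbitrarily small error.
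\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We study the derivation of the conservation law
\begin{equation}\label{law}
u_t+J(u)_x=0,\qquad u(x,0)=u^0(x),
\end{equation}
from a stochastic dynamics on configurations $\xi\in\{0,1\}^\Z$. The dynamics is specified by a range $r$ and by rates $c(w,w')\ge0$, indexed by words $w,w'\in\{0,1\}^r$, which vanish unless $w$ and $w'$ contain equally many ones. In each block of $r$ consecutive sites, the word $w$ is replaced by $w'$ at rate $c(w,w')$. We write $L$ for the generator and $P_t$ for the semigroup. We call $L$ a \emph{lattice gas} if, for some function $g$,
\begin{equation}\label{balance}
\sum_{w'}\big(c(w',w)-c(w,w')\big)=g(w_1,\dots,w_{r-1})-g(w_2,\dots,w_r).
\end{equation}
This is the usual local condition for all Bernoulli product measures $\nu_\rho$ to be invariant. The \emph{flux} is the polynomial
\begin{equation}\label{flux}
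J(\rho)=\sum_{w,w'}\nu_\rho(w)c(w,w')\sum_i i(w'_i-w_i).
\end{equation}
Sums of lattice gases are lattice gases, and their fluxes add. The moves $1^k0\to01^k$ and their mirror images show that every polynomial vanishing at $0$ and $1$ is a flux. A lattice gas is \emph{symmetric} if $c(w,w')=c(w',w)$, in which case its flux is zero. It is \emph{elliptic} if all exchanges of neighboring sites occur at rates bounded away from zero.

Given $u_L\ne u_R$, let $\phi(x)=u_L$ for $x\le0$ and $\phi(x)=u_R$ for $x>0$. A \emph{profile} is a piecewise continuous $u^0:\R\to[0,1]$ which equals $\phi$ outside a bounded interval. Start the process from the product measure with density $u^0(y/N)$ at site $y$, and set
\[
u^N(x,t)=\xi_{\lceil Nx\rceil}(Nt).
\]
We regard $u^N(\cdot,t)$ as a random element of $\mathcal U=\{v\in L^\infty(\R):0\le v\le1\}$, which is compact and metrizable in the weak* topology. The expected limit as $N\to\infty$ is the entropy solution of Kruzhkov \cite{Kru}. Recall that the shock $\phi(x-\sigma t)$, with $\sigma=(J(u_L)-J(u_R))/(u_L-u_R)$, is the entropy solution exactly when Ole\u{\i}nik's \emph{chord condition} holds: between the two states, the graph of $J$ lies below its chord if $u_L>u_R$, and above it if $u_L<u_R$.

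\medskip
Yau's relative entropy method \cite{Yau} gives convergence as long as the solution of \eqref{law} is smooth. Rezakhanlou \cite{Rez} proved convergence to the entropy solution for all times for \emph{attractive} systems, that is, systems which preserve the stochastic order. In one dimension, Bahadoran, Guiol, Ravishankar and Saada \cite{BGRS1,BGRS2} extended this to large classes of attractive dynamics. These results need no convexity of the flux; see \cite{SSS} for a recent example with an inflection point. Fritz \cite{Fr} and Fritz and T\'oth \cite{FT} went past shocks without attractiveness, at the price of adding a symmetric dynamics whose strength diverges with $N$. For a fixed non-attractive dynamics, convergence for all times is stated as an open problem in the recent notes \cite{Set}.

The difficulty is that a general lattice gas supplies only one entropy, namely
\[
\eta(u)=u\log u+(1-u)\log(1-u),
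\]
with entropy flux given by $q'=\eta'J'$. This is also the entropy that governs the large deviations studied by Jensen and Varadhan \cite{Var}. For strictly convex fluxes, one strictly convex entropy selects the entropy solution. This was proved by Panov \cite{Pan}, by De Lellis, Otto and Westdickenberg \cite{DOW}, and, for solutions with strong traces, by Krupa and Vasseur \cite{KV}. For non-convex fluxes, one entropy leaves room for \emph{non-classical} shocks, which are known to arise from diffusive-dispersive approximations \cite{JMS,LeF}. In particle systems, shocks violating the chord condition are familiar at a defect of the lattice \cite{Bah}. We know of no earlier proof that they occur in a translation-invariant elliptic lattice gas, where the noise visits every local configuration of the shock layer many times on the Euler scale.

\medskip
Our method comes from \cite{KV}, which builds on the work of Leger \cite{Leg} and of Serre and Vasseur \cite{SV}. There, a solution known to dissipate only one entropy is compared with a model solution through the relative entropy
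\[
\eta(a|b)=\eta(a)-\eta(b)-\eta'(b)(a-b).
\]
The shocks of the model are shifted according to the unknown solution. This makes the relative entropy decrease, and so the unknown solution inherits the structure of the model. Two inequalities are needed at a shift \cite[Lemma 3.3]{KV}. The first concerns the state $m$ with $\eta(m|u_L)=\eta(m|u_R)$. The second concerns the shocks of the unknown solution.

We take a non-classical shock as the model. The first inequality can still hold, but the second fails for certain classical shocks. We restore the contraction at the microscopic level, by adding symmetric moves that destroy every shock layer in which the relative entropy would grow. The layers that resist this treatment form a one-parameter family, and they lead to the following condition.

Let $\rho(\lambda)=e^\lambda/(1+e^\lambda)$ be the inverse of $\eta'$. For distinct $u_L,u_R\in(0,1)$, put
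\[
\lambda_L=\eta'(u_L),\qquad \lambda_R=\eta'(u_R),\qquad \theta=\lambda_L-\lambda_R,\qquad m=\int_0^1\rho(\lambda_R+\theta y)\,dy .
\]
This is the state $m$ mentioned above. For $\tau\in[0,1]$, define $\lambda_\tau$ and $\bar J(\tau)$ by
\begin{equation}\label{family}
\int_0^1\rho(\lambda_\tau+\tau\theta y)\,dy=m,\qquad
\bar J(\tau)=\int_0^1J\big(\rho(\lambda_\tau+\tau\theta y)\big)\,dy .
\end{equation}
The pairs $(u_L^\tau,u_R^\tau)=(\rho(\lambda_\tau+\tau\theta),\rho(\lambda_\tau))$ shrink from $(u_L,u_R)$ to $(m,m)$ as $\tau$ decreases.

\begin{definition}
The pair $(u_L,u_R)$ verifies the \emph{nested entropy condition} if $\theta\bar J(\tau)\le\theta\bar J(1)$ for all $\tau\in[0,1]$.
\end{definition}

The condition holds if each shock $(u_L^\tau,u_R^\tau)$ dissipates $\eta$. For the flux $\rho(1-\rho)(1-2\rho)$ it is equivalent to the single entropy inequality for $(u_L,u_R)$; see Lemma \ref{nested}.

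We say that a lattice gas \emph{avoids the entropy solution} for the states $u_L,u_R$ if for every profile $u^0$ there is $T\ge0$, with $T=0$ when $u^0=\phi$, such that the following holds. For each $t>T$, the entropy solution $u(\cdot,t)$ of \eqref{law} has a neighborhood $\mathcal O\subset\mathcal U$ with $\mathbb P(u^N(\cdot,t)\in\mathcal O)\to0$.

\begin{theorem}[Main theorem]\label{main}
Let $L_0$ be a lattice gas with flux $J$.
\begin{enumerate}
\item Let $(u_L,u_R)\in(0,1)^2$ verify the nested entropy condition, and let $\delta>0$. There is a symmetric lattice gas $S$ such that $L_0+S$ is elliptic and has the following property. For every profile $u^0$ and every $t\ge0$, each subsequential limit in law $v$ of $u^N(\cdot,t)$ satisfies, almost surely,
\begin{equation}\label{contraction}
\inf_{y\in\R}\int_\R\eta\big(v(x)|\phi(x-y)\big)\,dx\le\int_\R\eta\big(u^0(x)|\phi(x)\big)\,dx+\delta t .
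\end{equation}
\item If $J$ is neither convex nor concave on $[0,1]$, there are $u_L,u_R\in(0,1)$ and a symmetric lattice gas $S$ such that $L_0+S$ is elliptic and avoids the entropy solution for these states.
\end{enumerate}
\end{theorem}

The generator $S$ does not depend on $N$, and the data may be smooth and bounded away from $0$ and $1$. Taking for $L_0$ an attractive process with non-convex flux, such as $k$-step exclusion \cite{BGRS1}, we see that the invariant measures and the flux do not determine the Euler limit.

Theorem \ref{main} does not identify the limit or assert that it exists, and the moves in $S$ rearrange many particles at once. Our second result removes these two limitations in an example. Let $L_\varepsilon$ be the process in which each pair of neighboring sites is exchanged at rate $\varepsilon$, and in addition
\[
0100\to0010\quad\text{and}\quad1011\to1101\qquad\text{at rate }1 .
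\]
These rates are of Katz--Lebowitz--Spohn type \cite{KLS}. They satisfy \eqref{balance} with $g=-\one_{010}-\one_{101}$, and the flux is $J(\rho)=\rho(1-\rho)(1-2\rho)$ for every $\varepsilon$.

\begin{theorem}\label{explicit}
Let $0<\varepsilon<\frac14$ and consider $L_\varepsilon$.
\begin{enumerate}
\item If $u_L=0$, $u_R=1-\varepsilon$ and $u^0=\phi$, then for every $t\ge0$,
\[
u^N(\cdot,t)\to\phi(\cdot-\sigma t)\quad\text{in probability},\qquad\sigma=-\varepsilon(1-2\varepsilon).
\]
\item For all sufficiently small $u_L>0$ and $u_R=1-\varepsilon(1-u_L)$, the process avoids the entropy solution.
\end{enumerate}
\end{theorem}

The shock in (a) is undercompressive, since both $J'(0)$ and $J'(1-\varepsilon)$ exceed $\sigma$. The entropy solution with the same data consists of a shock from $0$ to $\frac34$, of speed $-\frac18$, followed by a rarefaction.

The paper is organized as follows. Section \ref{sec:prelim} shows that a positive supersolution for the time-reversed dynamics bounds the law of the process by a mixture of shifted shocks. Section \ref{sec:construction} constructs the symmetric moves and the supersolution. In Section \ref{sec:prop} we obtain the microscopic contraction (Proposition \ref{mainprop}), for which the nested entropy condition is also necessary. Section \ref{sec:end} passes to the Euler scale. Two proofs are deferred to the appendix.

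\section{Preliminaries}\label{sec:prelim}

For a shock $(u_-,u_+)$ with speed $\sigma$, let $\chi$ be the affine function that agrees with $J$ at $u_\pm$. Integration by parts expresses its entropy dissipation as
\begin{equation}\label{diss}
D(u_-,u_+):=q(u_-)-q(u_+)-\sigma\big(\eta(u_-)-\eta(u_+)\big)=\int_{u_+}^{u_-}(\chi-J)\,\eta''\,du .
\end{equation}
The single entropy inequality for this shock is $D\ge0$.

\begin{lemma}[The nested entropy condition]\label{nested}\leavevmode
\begin{enumerate}
\item For $0<\tau\le1$ we have $\tau^2\theta\bar J'(\tau)=D(u_L^\tau,u_R^\tau)$.
\item For $J(\rho)=\rho(1-\rho)(1-2\rho)$, the nested entropy condition holds if and only if $D(u_L,u_R)\ge0$.
\item If the polynomial $J$ is neither convex nor concave on $[0,1]$, then some pair in $(0,1)^2$ verifies the nested entropy condition and violates the chord condition.
\end{enumerate}
\end{lemma}

\begin{proof}
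(a) By \eqref{family}, subtracting an affine function from $J$ changes neither side. So we may assume $\chi=0$ at the given $\tau$. Then
\[
\tau\theta\bar J(\tau)=\int_{\lambda_\tau}^{\lambda_\tau+\tau\theta}J(\rho(\lambda))\,d\lambda
\]
equals $-D(u_L^\tau,u_R^\tau)$. Its derivative at this $\tau$ is zero, because the integrand vanishes at both ends. The formula follows.

(b) With $u_-=z+a$ and $u_+=z-a$, formula \eqref{diss} reads
\[
D=2\int_{-a}^a(a^2-y^2)\big(y+3z-\tfrac32\big)\eta''(z+y)\,dy .
\]
Since $\eta''(u)$ increases with $|u-\frac12|$, this has the sign of $a(z-\frac12)$. Since $\rho(\lambda)-\frac12$ is odd and increasing, $u_L^\tau+u_R^\tau-1$ has the sign of $m-\frac12$. Hence the sign of $D(u_L^\tau,u_R^\tau)$ does not depend on $\tau$, and (a) applies.

(c) Let $J''$ change sign at $m\in(0,1)$. For real $s$, let $\lambda(s)$ solve $\int_0^1\rho(\lambda+sy)\,dy=m$. The function $s\mapsto\int_0^1J(\rho(\lambda(s)+sy))\,dy$ is even and analytic, so it is monotone on some interval $[0,s_0]$. Take a small $\theta>0$ if it is nondecreasing there, and a small $\theta<0$ otherwise. Then $u_L=\rho(\lambda(\theta)+\theta)$ and $u_R=\rho(\lambda(\theta))$ verify the nested entropy condition.

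These states are $m\pm a+O(a^2)$, with $a=m(1-m)\theta/2$. Up to an affine function, $J(u)=c(u-m)^k+O(|u-m|^{k+1})$ with $c\ne0$ and $k\ge3$ odd. Therefore $a^{-k}(J-\chi)(m+ay)\to c(y^k-y)$ as $\theta\to0$. For small $\theta$, the difference $J-\chi$ thus takes both signs between the states.
\end{proof}

To a configuration we attach a height function $H$, defined up to an additive constant by $H(y)-H(y-1)=\xi_y-m$. By convention, a move changes $H$ only inside its block. For an integer $\ell\ge1$, put
\[
Z_X=\exp\Big(\frac\theta\ell\sum_{y=X}^{X+\ell-1}H(y)\Big),\qquad
\Lambda=\theta\bar J(1)=\int_{\lambda_R}^{\lambda_L}J(\rho(\lambda))\,d\lambda .
\]
All our relations are homogeneous in $Z$, so the additive constant plays no role.

Let $k(x)$ equal $1$ for $x\le0$, $1-x$ on $[0,1]$, and $0$ for $x\ge1$. Let $\mu_X^\ell$ be the product measure with density $\rho\big(\lambda_R+\theta k((y-X)/\ell)\big)$ at site $y$. This is a shock of width $\ell$ placed at $X$. We write $\mu_X=\mu_X^1$ for the sharp shock. Since $\theta m=\log(1+e^{\lambda_L})-\log(1+e^{\lambda_R})$, comparing consecutive values of $X$ gives
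\begin{equation}\label{RN}
\frac{d\mu_X^\ell}{d\mu_0^\ell}=\frac{Z_X}{Z_0}.
\end{equation}
Likewise, a move $\xi\to\xi'$ multiplies the $\mu_X^\ell$-probability of a large cylinder by $Z_X(\xi')/Z_X(\xi)$. For $\ell=1$, $Z_X$ is G\"artner's exponential of the height \cite{Gar}. Product shock measures are known to evolve exactly in some attractive models \cite{Bal,BS}; we will only need an inequality.

Let $L^*$ be the generator with the reversed rates $c^*(w,w')=c(w',w)$.

\begin{lemma}[The adjoint with respect to a shock]\label{adjoint}
For all functions $F,\psi$ depending on finitely many sites,
\[
\int\psi\,LF\,d\mu_X^\ell=\int F\,Z_X^{-1}(L^*-\Lambda)(\psi Z_X)\,d\mu_X^\ell .
\]
\end{lemma}

\begin{proof}
Let $d(w)$ be the left side of \eqref{balance}, and let $G(\lambda)$ be the mean of $g$ under $\nu_{\rho(\lambda)}$. Exchanging $w$ and $w'$ in \eqref{flux} and then using \eqref{balance}, we find
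\[
J(\rho(\lambda))=\sum_ii\operatorname{Cov}(w_i,d)=-\sum_i\operatorname{Cov}\big(w_i,g(w_1,\dots,w_{r-1})\big)=-G'(\lambda).
\]
Now write $LF$ as a sum over the blocks with positions $x\in[-n,n]$, for large $n$, and change variables in the gain term of each move. Denoting translates by subscripts, we get
\[
\int\psi\,LF\,d\mu_X^\ell=\int F\Big(Z_X^{-1}L^*(\psi Z_X)+\psi\sum_{|x|\le n}d_x\Big)d\mu_X^\ell .
\]
The last sum telescopes to $g_{-n}-g_{n+1}$. This is independent of $F\psi$ and has mean $G(\lambda_L)-G(\lambda_R)=-\Lambda$.
\end{proof}

\begin{lemma}[Supersolutions]\label{super}
Let $\gamma>0$, and let $\psi_X$ be the translates of a nonnegative function of finitely many sites. Put
\[
f=\sum_{X\in\Z}e^{-\gamma|X|}\psi_XZ_X,\qquad M=\sum_{X\in\Z}e^{-\gamma|X|}\psi_X\,\mu_X^\ell .
\]
If $L^*f\le(\Lambda+\delta)f$ whenever $\sum_Xe^{-\gamma|X|}Z_X<\infty$, then $MP_t\le e^{\delta t}M$ for all $t\ge0$.
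\end{lemma}

\begin{proof}
By \eqref{RN}, the series $\sum_Xe^{-\gamma|X|}Z_X/Z_0$ converges in $L^1(\mu_0^\ell)$, and $M=(f/Z_0)\mu_0^\ell$. Also $|L^*(\psi_XZ_X)|\le CZ_X$, with absolute convergence over the moves. Summing Lemma \ref{adjoint} over $X$ gives
\[
\int LF\,dM=\int F\,Z_0^{-1}(L^*-\Lambda)f\,d\mu_0^\ell .
\]
Functions of finitely many sites form a core for the Feller semigroup $P_t$ \cite[Theorem I.3.9]{Lig}, so the identity extends to the domain of $L$. Applying it to $P_tF$ with $F\ge0$ yields $\frac d{dt}\int P_tF\,dM\le\delta\int P_tF\,dM$.
\end{proof}

\section{Construction of the symmetric moves}\label{sec:construction}

This section is devoted to the following statement.

\begin{proposition}[Existence of a supersolution]\label{construction}
Let $L_0$ be a lattice gas, let $u_L>u_R$ verify the nested entropy condition, and let $\delta>0$. There are $\ell\ge1$, $\gamma>0$ and a symmetric lattice gas $S$ such that $f=\sum_Xe^{-\gamma|X|}Z_X$ satisfies
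\[
(L_0^*+S)f\le(\Lambda+\delta)f
\]
wherever it is finite.
\end{proposition}

Here $\theta>0$. The function $j_y=L_0^*H(y)$ depends on the sites within distance $r$ of $y$, and its mean under $\nu_\rho$ is $J(\rho)$. Only $O(\ell)$ moves of $L_0^*$ affect $\log Z_X$, and each changes it by $O(1/\ell)$. Hence
\begin{equation}\label{drift}
\frac{L_0^*Z_X}{Z_X}=\theta\bar\jmath_X+O(1/\ell),\qquad\bar\jmath_X=\frac1\ell\sum_{y=X}^{X+\ell-1}j_y .
\end{equation}
Put $\alpha=\delta/(2\theta)$, and call $X$ \emph{fast} if $\bar\jmath_X\ge\bar J(1)+\alpha$. The new moves must compensate for the fast sites.

From now on a \emph{word} is a configuration on the box $(-4\ell,5\ell]$. It is fast if $0$ is fast. For a word $w$, normalize $H(-4\ell)=0$ and let $h_w(x)=\ell^{-1}H(\ell x)$, with linear interpolation. This function belongs to
\[
\mathcal K=\{h:[-4,5]\to\R\text{ Lipschitz}:\ h(-4)=0,\ 0\le u_h\le1\},\qquad u_h:=h'+m,
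\]
which is compact in the uniform norm $\|\cdot\|$. For $h\in\mathcal K$, define
\[
\Sigma(h)=-\int_{-4}^5\eta(u_h)\,dx,\qquad V_h(x)=\int_x^{x+1}h,\qquad V^*(h)=\max_{|x|\le4}V_h(x).
\]
We write $\Sigma_{a,b}$ when the first integral is restricted to $[a,b]$. With $F(w)=\sum_{|Y|\le4\ell}Z_Y(w)$, we have
\begin{equation}\label{scale}
\log Z_Y(w)=\theta\ell V_{h_w}(Y/\ell)+O(1),\qquad\log F(w)=\theta\ell V^*(h_w)+O(\log\ell).
\end{equation}
Up to terms fixed by the mass in the box, $-\Sigma(h)-\theta V^*(h)$ is the relative entropy of $u_h$ with respect to the smoothed shock, minimized over shifts.

\subsection{Two lemmas for the proof of Proposition \ref{construction}}

The first lemma says that one can lower both the peak of $V_h$ and this relative entropy, except at profiles whose current is at most $\bar J(1)$.

\begin{lemma}[Structural lemma]\label{structure}
Let $h\in\mathcal K$ satisfy $V_h(0)=V^*(h)$. Let $\kappa\ge0$, with $\kappa>0$ if $\int_0^1J(u_h)\le\bar J(1)$. Then there are $a\in[-3,0]$, $b\in[1,4]$ and $\tilde h\in\mathcal K$, equal to $h$ outside $(a,b)$, such that
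\begin{equation}\label{gain}
\Sigma(\tilde h)+\theta V^*(\tilde h)>\Sigma(h)-\kappa+\theta V^*(h),
\end{equation}
and at least one of the following holds:
\[
\textup{(i)}\ \ V^*(\tilde h)<V_h(0);\qquad\qquad\textup{(ii)}\ \ \tilde h\le h\ \text{ and }\ V_{\tilde h}(0)<V_h(0).
\]
\end{lemma}

\begin{proof}
Write $V_0=V_h(0)$.

\emph{Case 1: $V_h(x_1)=V_0$ for some $x_1$ with $2\le|x_1|\le4$.}
Since $V_h(\pm1)\le V_0$, there are $a\in[-1,0]$ and $b\in[1,2]$ with $h(a),h(b)\le V_0$. The interval $[x_1,x_1+1]$ does not meet $(a,b)$. So every $\tilde h\le h$ that equals $h$ outside $(a,b)$ has $V^*(\tilde h)=V_0$.

If $h$ is not constant on $[0,1]$, it exceeds its mean $V_0$ somewhere in that interval. Take $\tilde h=\min(h,V_0)$ on $[a,b]$. Each excursion above $V_0$ is replaced by a segment, so $\Sigma(\tilde h)>\Sigma(h)$ by strict convexity of $\eta$.

If $h$ is constant on $[0,1]$, then $\int_0^1J(u_h)=\bar J(0)\le\bar J(1)$, so $\kappa>0$. Subtract from $h$ a tent function supported in $[0,1]$, so shallow that $\tilde h\in\mathcal K$ and $\Sigma(\tilde h)>\Sigma(h)-\kappa$. In both situations \eqref{gain} and (ii) hold.

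\emph{Case 2: $V_h(x)<V_0$ for $2\le|x|\le4$.}
Choose $a\in[-3,-2]$ and $b\in[3,4]$ with $h(a),h(b)<V_0$. All competitors below belong to $\mathcal K$ and equal $h$ outside $(a,b)$. Let $h^0$ be the competitor that is affine on $[a,b]$. It maximizes $\Sigma$, and
\begin{equation}\label{line}
V_{h^0}(x)<V_0\qquad\text{for }|x|\le2 .
\end{equation}
In particular $h\ne h^0$, so the mean of $u_h$ on $[a,b]$ lies in $(0,1)$.

For $\tau\in[0,1]$, define the competitor $h^\tau$ by
\[
u_{h^\tau}(x)=\rho\big(\beta_\tau+\tau\theta k(x)\big)\qquad\text{on }(a,b),
\]
where $\beta_\tau$ is determined by $h^\tau(b)=h(b)$. It depends continuously on $\tau$. Every competitor $\hat h$ has $V_{\hat h}(0)=h(a)+\int_a^bk\hat h'$, and $\rho(\lambda)$ is the only maximizer of $\lambda u-\eta(u)$. Hence $h^\tau$ is the only maximizer of $\Sigma(\hat h)+\tau\theta V_{\hat h}(0)$.

Fix a $\tau$ with $V_{h^\tau}(0)=V_0$ if there is one. Otherwise take $\tau=1$, and note that then $V_{h^1}(0)<V_0$ by \eqref{line}. In either event, the concave functional
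\[
\Phi(\hat h)=\Sigma(\hat h)+\theta\min\big(V_{\hat h}(0),V_0\big)
\]
satisfies
\[
\Phi(h^\tau)-\Phi(h)=\Sigma(h^\tau)-\Sigma(h)+\tau\theta\big(V_{h^\tau}(0)-V_0\big)\ge0,
\]
with equality only if $h=h^\tau$. Suppose that $h=h^\tau$. As $0$ maximizes $V_h$, we have $h(1)=h(0)$, that is, $\int_0^1u_h=m$. Thus $\beta_\tau=\lambda_\tau$, and $\int_0^1J(u_h)=\bar J(\tau)\le\bar J(1)$. So in this situation $\kappa>0$. By concavity, it follows in all situations that
\begin{equation}\label{Phi}
\Phi\big((1-s)h+sh^\tau\big)>\Phi(h)-\kappa\qquad\text{for }0<s\le1 .
\end{equation}

It remains to lower the maximum. Put $h_{s,p}=(1-p)\big((1-s)h+sh^\tau\big)+ph^0$. Then $\Sigma(h_{s,p})\ge\Sigma(h_{s,0})$. Choose $p_0\in(0,1)$ so small that $V_{h_{s,p}}(x)<V_0$ for $2\le|x|\le4$ and $s,p\in[0,p_0]$. By \eqref{line}, $V^*(h_{0,p_0})<V_0$. Fix $s\in(0,p_0]$ with $V^*(h_{s,p_0})<V_0$. For every $\zeta>0$ there is $p\in[0,p_0]$ such that
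\[
\min\big(V_{h_{s,0}}(0),V_0\big)-\zeta\le V^*(h_{s,p})<V_0 .
\]
Indeed, take $p=0$ if $V^*(h_{s,0})<V_0$, and use the intermediate value theorem otherwise. For small $\zeta$, \eqref{Phi} shows that $\tilde h=h_{s,p}$ satisfies \eqref{gain} and (i).
\end{proof}

The margin $\kappa$ is available because fast words are exponentially rare near the exceptional profiles. Given $a$ and $b$, call two words \emph{related} if they have the same number of particles and agree outside $(\lceil a\ell\rceil,\lfloor b\ell\rfloor]$.

\begin{lemma}[Counting words]\label{count}
There is $\kappa_0>0$, depending only on $L_0$ and $\alpha$, with the following property. Let $h,\tilde h\in\mathcal K$ agree outside $(a,b)$, where $[0,1]\subset[a,b]\subset[-3,4]$. Put $\kappa(h)=\kappa_0$ if $\int_0^1J(u_h)\le\bar J(1)$, and $\kappa(h)=0$ otherwise. For each $\zeta>0$ there is $\zeta'\in(0,\zeta)$ such that, for all large $\ell$:
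\begin{enumerate}
\item Each class of related words contains at most $e^{\ell(\Sigma_{a,b}(h)-\kappa(h)+\zeta)}$ fast words $w$ with $\|h_w-h\|<\zeta'$.
\item If $\|h_w-h\|<\zeta'$, there is a set $\mathcal T(w)$ of at least $e^{\ell(\Sigma_{a,b}(\tilde h)-\zeta)}$ words $w'$, related to $w$, with $\|h_{w'}-\tilde h\|<\zeta$. If $\tilde h\le h$, one can also require $h_{w'}\le h_w$ for all $w'\in\mathcal T(w)$.
\end{enumerate}
\end{lemma}

The proof is in Section \ref{sec:count}.

\subsection{Proof of Proposition \ref{construction}}

Put $\gamma=(\log2)/(4\ell)$ and $W_X=e^{-\gamma|X|}Z_X$. The weights $e^{-\gamma|X|}$ change by a factor of at most $2$ over a distance $4\ell$.

\medskip
\noindent\emph{Claim.} For each $h\in\mathcal K$ there are $\zeta_h,c_h>0$ such that the following holds for all large $\ell$. Let $\mathcal B_h$ be the set of fast words with $\|h_w-h\|<\zeta_h$. There are symmetric, mass-preserving rates on words whose generator $S_{h,X}$, acting in the box $X+(-4\ell,5\ell]$, satisfies
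\begin{equation}\label{claim}
S_{h,X}f\le-\tfrac12W_X\one_{\mathcal B_h}(w)+4e^{-c_h\ell}\sum_{|Y-X|\le4\ell}W_Y
\end{equation}
for every $X$. Here $w$ is the word in that box.

\medskip
\noindent\emph{Proof of the claim.}
If $V_h(0)<V^*(h)$, then \eqref{scale} gives $Z_0(w)\le e^{-c_h\ell}F(w)$ for all $w$ near $h$, and \eqref{claim} holds with $S_{h,X}=0$.

Otherwise, take $\tilde h$ from Lemma \ref{structure} with $\kappa=\kappa(h)$. Apply Lemma \ref{count} with a small $\zeta$, and put $\zeta_h=\zeta'$. For $w\in\mathcal B_h$, let $Q(w,\cdot)$ be the uniform distribution on $\mathcal T(w)$. For other $w$, let $Q(w,\cdot)=0$. The rates are
\[
Q(w,w')+Q(w',w).
\]
A move between related words leaves $W_Y$ unchanged for $|Y-X|>4\ell$.

Consider first a move $w\to w'$ with $Q(w,w')>0$, and let $\zeta$ be small and $\ell$ large. Under alternative (i), \eqref{scale} gives $F(w')\le\frac14Z_0(w)$. So after the move, $\sum_{|Y-X|\le4\ell}W_Y$ is at most half the old value of $W_X$. Under alternative (ii), no $W_Y$ increases, and $W_X$ loses at least half its value. In both cases $f$ decreases by at least $\frac12W_X$. This gives the first term of \eqref{claim}.

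Consider next the reverse moves out of a word $w'$. By Lemma \ref{count} and \eqref{scale},
\[
\sum_wQ(w,w')\frac{F(w)}{F(w')}\le\ell^{C}\exp\Big(\ell\big[\Sigma(h)-\kappa(h)+\theta V^*(h)-\Sigma(\tilde h)-\theta V^*(\tilde h)+(2+2\theta)\zeta\big]\Big).
\]
By \eqref{gain}, this is at most $e^{-c_h\ell}$ for some $c_h>0$, if $\zeta$ is small and $\ell$ is large. The increase of $f$ in a reverse move is at most the new value of $\sum_{|Y-X|\le4\ell}W_Y$. Allowing a factor $4$ for the weights, we obtain the second term of \eqref{claim}. The claim is proved.

\medskip
Cover $\mathcal K$ by finitely many of the open balls with centers $h$ and radii $\zeta_h$, say those centered at $h_1,\dots,h_n$. This cover does not depend on $\ell$, and every fast word belongs to some $\mathcal B_{h_i}$. Let $c=\min_ic_{h_i}$ and $K=4\theta\|j_0\|_\infty$, and define
\[
S=K\sum_{X\in\Z}\sum_{i=1}^nS_{h_i,X}.
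\]
This is a symmetric lattice gas of range $9\ell$. Since $|\bar J(1)|\le\|j_0\|_\infty$, \eqref{drift} and \eqref{claim} give
\begin{align*}
L_0^*f&\le\Big(\Lambda+\frac\delta2+O(1/\ell)\Big)f+\frac K2\sum_{X\text{ fast}}W_X,\\
Sf&\le-\frac K2\sum_{X\text{ fast}}W_X+4Kn(8\ell+1)e^{-c\ell}f .
\end{align*}
Add the two inequalities and fix $\ell$ large. \qed

\section{Main proposition}\label{sec:prop}

The microscopic form of contraction up to a shift is the following inequality between measures:
\begin{equation}\label{star}
\mu_0P_t\le Ce^{\delta t}\sum_{X\in\Z}e^{-\gamma|X|}\mu_X\qquad\text{for all }t\ge0 .
\end{equation}
It makes sense also when $u_L=0$, with $\mu_X$ the product measure of density $\phi(y-X)$ at site $y$.

\begin{proposition}[Main proposition]\label{mainprop}\leavevmode
\begin{enumerate}
\item Let $L_0$ be a lattice gas, and let $(u_L,u_R)\in(0,1)^2$ verify the nested entropy condition. For every $\delta>0$ there is a symmetric $S$ such that $L_0+S$ is elliptic and satisfies \eqref{star} for some $C,\gamma>0$.
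\item Conversely, if a lattice gas satisfies \eqref{star} for distinct $u_L,u_R\in(0,1)$ and some $C,\gamma>0$, then $\theta\bar J(\tau)\le\theta\bar J(1)+\delta$ for all $\tau\in[0,1]$.
\item Let $0<\varepsilon<1$, $0\le u_L<1$, $u_R=1-\varepsilon(1-u_L)$ and $0<\gamma\le\log(1/\varepsilon)$. Then $L_\varepsilon$ satisfies \eqref{star} with $C=1$ and $\delta=C_\varepsilon(u_L+\gamma)$, where $C_\varepsilon$ depends only on $\varepsilon$.
\end{enumerate}
\end{proposition}

Part (b) is not needed for the theorems and is proved in Section \ref{sec:converse}.

\subsection{Proof of part (a)}
Reflection of the lattice exchanges the two states and changes the signs of $\theta$ and $J$. It preserves the nested entropy condition and \eqref{star}, so we may assume $u_L>u_R$. Adding symmetric simple exclusion to $L_0$, we may also assume that $L_0$ is elliptic.

Take $\ell$, $\gamma$ and $S$ from Proposition \ref{construction}. Then $(L_0+S)^*=L_0^*+S$, and $L_0+S$ has the same flux as $L_0$, hence the same $\Lambda$. Lemma \ref{super} with $\psi=1$ gives
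\[
\mu_0^\ell P_t\le MP_t\le e^{\delta t}\sum_Xe^{-\gamma|X|}\mu_X^\ell .
\]
The measures $\mu_X^\ell$ and $\mu_X$ differ in only $\ell-1$ marginals. Each is therefore bounded by a constant multiple of the other, uniformly in $X$, and \eqref{star} follows. \qed

\subsection{Proof of part (c)}
Constants in this proof depend only on $\varepsilon$. Suppose first that $u_L>0$, and take $\ell=1$. Then
\begin{equation}\label{ratios}
\frac{Z_X}{Z_{X-1}}=\frac{u_L}{u_R}\quad\text{if }\xi_X=1,\qquad
\frac{Z_X}{Z_{X-1}}=\frac{1-u_L}{1-u_R}=\frac1\varepsilon\quad\text{if }\xi_X=0 .
\end{equation}
We use Lemma \ref{super} with $\psi_X=\xi_{X+1}$. Thus $f$ is a sum over particles, in which a particle at $x$ carries the weight $e^{-\gamma|x-1|}Z_{x-1}$. A jump changes only the weight of the jumping particle. Up to a factor $1+O(\gamma)$, a jump to the left multiplies it by $\varepsilon$, and a jump to the right by $1/\varepsilon$.

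The generator $L_\varepsilon^*$ consists of exchanges at rate $\varepsilon$ and of the moves $0010\to0100$ and $1101\to1011$ at rate $1$. Call a particle at $x$ \emph{free} if $\xi_{x-2}=\xi_{x-1}=0$. If $\xi_{x+1}=1$, a free particle can only jump left, at rate $\varepsilon$. If $\xi_{x+1}=0$, it jumps left at rate $1+\varepsilon$ and right at rate $\varepsilon$. Since
\[
(1+\varepsilon)(\varepsilon-1)+\varepsilon\Big(\frac1\varepsilon-1\Big)=\varepsilon(\varepsilon-1),
\]
in both cases $L_\varepsilon^*$ multiplies its weight by $\varepsilon(\varepsilon-1)+O(\gamma)$.

For a particle that is not free, $L_\varepsilon^*$ multiplies the weight by a bounded number. By \eqref{ratios}, that weight is $O(u_L)$ times the weight of the preceding particle. Summing over particles,
\[
L_\varepsilon^*f\le\big(\varepsilon(\varepsilon-1)+O(u_L+\gamma)\big)f .
\]
On the other hand,
\[
\Lambda=\int_{u_R}^{u_L}(1-2u)\,du=\varepsilon(\varepsilon-1)+O(u_L).
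\]
Lemma \ref{super} therefore applies with $\delta=C_\varepsilon(u_L+\gamma)$. The first particle at a site $x\ge1$ has weight $(e^{-\gamma}/\varepsilon)^{x-1}Z_0\ge Z_0$. Hence $\mu_0\le M\le\sum_Xe^{-\gamma|X|}\mu_X$, and \eqref{star} holds with $C=1$.

As $u_L\to0$, both sides of \eqref{star} converge weakly, because $P_t$ is Feller. This gives the case $u_L=0$. \qed

\section{Main proposition implies the theorems}\label{sec:end}

\subsection{Passage to the Euler scale}
We set $\eta(0|0)=0$ and $\eta(a|0)=\infty$ for $a>0$. Since $\eta''\ge4$, we always have
\begin{equation}\label{pinsker}
\eta(a|b)\ge2(a-b)^2 .
\end{equation}
Write $\phi_y=\phi(\cdot-y)$, and define
\[
I_\gamma(v)=\min_{y\in\R}\Big(\gamma|y|+\int_\R\eta(v|\phi_y)\,dx\Big),\qquad E_0=\int_\R\eta(u^0|\phi)\,dx .
\]

\begin{lemma}\label{euler}
The function $I_\gamma$ is lower semicontinuous on $\mathcal U$. Assume \eqref{star}, and assume that either $u_L,u_R\in(0,1)$ or $u^0=\phi$. If a closed set $\mathcal C\subset\mathcal U$ does not meet $\{I_\gamma\le E_0+\delta t\}$, then $\mathbb P(u^N(\cdot,t)\in\mathcal C)\to0$. In particular, every subsequential limit in law of $u^N(\cdot,t)$ is supported on $\{I_\gamma\le E_0+\delta t\}$.
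\end{lemma}

\begin{proof}
By convex duality,
\begin{equation}\label{dual}
\int\eta(v|\phi_y)\,dx=\sup_{\psi\in C_c(\R)}\int\Big(v\psi-\log\big(1-\phi_y+\phi_ye^\psi\big)\Big)dx .
\end{equation}
The left side is therefore jointly lower semicontinuous in $(y,v)$. So the minimum defining $I_\gamma$ is attained, and $I_\gamma$ is lower semicontinuous.

Let $\mathcal C_N$ be the set of configurations $\xi$ for which $x\mapsto\xi_{\lceil Nx\rceil}$ lies in $\mathcal C$. We claim that
\begin{equation}\label{LD}
\limsup_{N\to\infty}\frac1N\log\sum_Xe^{-\gamma|X|}\mu_X(\mathcal C_N)\le-\min_{\mathcal C}I_\gamma .
\end{equation}
The terms with $|X|>RN$ contribute $O(e^{-\gamma RN})$. Fix $(y,v)\in[-R,R]\times\mathcal C$, a function $\psi$, and $\zeta>0$, and let $B$ be the integral on the right of \eqref{dual}. By the exponential Chebyshev inequality, when $X/N$ is near $y$, a small neighborhood of $v$ has $\mu_X$-probability at most $e^{-N(B-\zeta)}$ for large $N$. Optimizing in $\psi$, taking a finite cover of $[-R,R]\times\mathcal C$, and letting $R\to\infty$ proves \eqref{LD}.

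Let $\pi_N$ be the initial law. Under $\pi_N$, the variable $\log(d\pi_N/d\mu_0)$ is a sum of $O(N)$ independent terms with bounded variances, and its mean is $NE_0+o(N)$. So it is at most $N(E_0+\zeta)$ with probability tending to one. By \eqref{star},
\[
\mathbb P\big(u^N(\cdot,t)\in\mathcal C\big)\le o(1)+Ce^{N(E_0+\zeta+\delta t)}\sum_Xe^{-\gamma|X|}\mu_X(\mathcal C_N).
\]
Since $\min_{\mathcal C}I_\gamma>E_0+\delta t$, the right side tends to zero for small $\zeta$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Part (a) follows from Proposition \ref{mainprop}(a) and Lemma \ref{euler}.

For part (b), take the pair given by Lemma \ref{nested}(c). The entropy solution with data $\phi$ has the form $U(x/t)$, where $U=\phi$ outside a bounded interval. Since the chord condition fails, $U$ is not a translate of $\phi$. Hence
\[
c_0:=\min_y\|U-\phi_y\|_{L^2(\R)}>0 .
\]
Choose $S$ so that \eqref{star} holds with $\delta\le c_0^2$. Let $u$ be the entropy solution with data $u^0$. Kruzhkov's $L^1$ contraction \cite{Kru} gives
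\[
\|u(\cdot,t)-U(\cdot/t)\|_{L^2}^2\le\|u(\cdot,t)-U(\cdot/t)\|_{L^1}\le\|u^0-\phi\|_{L^1}.
\]
By scaling and \eqref{pinsker},
\[
I_\gamma\big(u(\cdot,t)\big)\ge2\Big(c_0\sqrt t-\|u^0-\phi\|_{L^1}^{1/2}\Big)_+^2 .
\]
This exceeds $E_0+\delta t$ for all large $t$, and for all $t>0$ if $u^0=\phi$. For such $t$, lower semicontinuity provides a closed neighborhood of $u(\cdot,t)$ to which Lemma \ref{euler} applies. \qed

\subsection{Proof of Theorem \ref{explicit}}
(a) Let $v$ be a subsequential limit in law of $u^N(\cdot,t)$. Apply Proposition \ref{mainprop}(c) and Lemma \ref{euler} with $\gamma=1/n$. Almost surely, for every $n$ there is $y_n$ such that
\[
\frac{|y_n|}n+2\|v-\phi_{y_n}\|_{L^2}^2\le\frac{C_\varepsilon t}n .
\]
Thus $v=\phi_y$ for a random $y$ with $|y|\le C_\varepsilon t$.

Conservation of mass identifies $y$. Let $\psi\in C_c^\infty(\R)$ equal $1$ on $[-R,R]$, where $R>C_\varepsilon t$. Let $i_z$ be the instantaneous current across the bond $(z,z+1)$. By Dynkin's formula,
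\[
\int\psi\,\big(u^N(\cdot,t)-u^N(\cdot,0)\big)\,dx=\int_0^t\frac1N\sum_z\psi'(z/N)\,i_z(\xi(Ns))\,ds+o(1)
\]
in probability, since the martingale has variance $O(1/N)$. The rates are bounded and of finite range, so discrepancies spread at finite speed in the graphical construction. If $R$ is large, then with probability tending to one the process agrees up to time $Nt$ with a stationary process of density $u_L$ on $z<-RN/2$, and with one of density $u_R$ on $z>RN/2$. By the law of large numbers for product measures, the right side tends to $t(J(u_L)-J(u_R))$. The left side tends in law to $y(u_L-u_R)$. Hence $y=\sigma t$, where $\sigma=J(1-\varepsilon)/(1-\varepsilon)=-\varepsilon(1-2\varepsilon)$. The limit is deterministic, so the whole sequence converges in probability.

(b) The function $J(u)/u=(1-u)(1-2u)$ has its strict minimum at $u=\frac34<1-\varepsilon$. So the pair $(0,1-\varepsilon)$ violates the chord condition, and its constant $c_0$ is positive. The Riemann solution $U$ depends continuously in $L^1_{\rm loc}$ on the two states and equals $\phi$ outside a fixed interval. Therefore $c_0$ stays bounded below as $u_L\to0$. For small $u_L$ and $\gamma$, Proposition \ref{mainprop}(c) gives \eqref{star} with $\delta\le c_0^2$, and we conclude as in the proof of Theorem \ref{main}(b). \qed

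\section{Appendix}

\subsection{Proof of Lemma \ref{count}}\label{sec:count}
(a) Average $u_h$ over a fine partition of $[a,b]$, and move the resulting values slightly toward $\frac12$. This gives a step function $\hat u$ with values in $(0,1)$ such that
\[
-\int_a^b\big(u_h\log\hat u+(1-u_h)\log(1-\hat u)\big)\le\Sigma_{a,b}(h)+\frac\zeta2,\qquad
\int_0^1|J(\hat u)-J(u_h)|\le\frac\alpha3 .
\]
Freeze the letters outside $(\lceil a\ell\rceil,\lfloor b\ell\rfloor]$, and draw the others independently with means $\hat u(y/\ell)$. If $\zeta'$ is small and $\ell$ is large, each word with these frozen letters and with $\|h_w-h\|<\zeta'$ has probability at least $e^{-\ell(\Sigma_{a,b}(h)+\zeta)}$. This proves (a) when $\kappa(h)=0$.

Otherwise, the mean of $\bar\jmath_0$ is at most $\bar J(1)+\alpha/2$ for large $\ell$. The variable $\bar\jmath_0$ depends on at most $\ell+2r$ letters, and each of them changes it by at most $C/\ell$, where $C$ depends only on $L_0$. By the Azuma--Hoeffding inequality, the word is fast with probability at most $e^{-\kappa_0\ell}$, where $\kappa_0>0$ depends only on $L_0$ and $\alpha$. This proves (a).

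(b) Call the rescaled height functions of configurations \emph{paths}. We first record a basic count. Let $\hat h$ be a function on an interval $[a',b']$ with $0\le u_{\hat h}\le1$, and let $\zeta''>0$. Suppose that two lattice endpoints, joined by some path, are sufficiently close to the endpoints of the graph of $\hat h$. Then for large $\ell$ they are joined by at least $e^{\ell(\Sigma_{a',b'}(\hat h)-\zeta'')}$ paths within distance $\zeta''$ of $\hat h$.

To see this, start from the given left endpoint and approximate the increments of $\hat h$ by a path. Clip this path between the lowest and the highest path with the given endpoints. The result has the right endpoints and is as close to $\hat h$ as we wish. Now permute its letters arbitrarily within each cell of a fixed partition of mesh less than $\zeta''/2$. All the resulting paths stay within $\zeta''$ of $\hat h$. Stirling's formula, the uniform continuity of $\eta$, and Jensen's inequality on each cell give the stated number. With $\hat h=\tilde h$ on $[a,b]$, this proves the first assertion of (b).

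Suppose now that $\tilde h\le h$. On $[a,b]$, let $\underline h$ be the lowest admissible function with the endpoints of $h$. It has slope $-m$ and then slope $1-m$. Let $\underline h_w$ be the path of the lowest word related to $w$. Then $\underline h_w\le h_w$, and $\underline h_w$ is within $O(\zeta'+1/\ell)$ of $\underline h$ on $[a,b]$. If $\tilde h=\underline h$ there, then $\Sigma_{a,b}(\tilde h)=0$ and this one path suffices.

Otherwise, $\tilde h-\underline h$ is first nondecreasing and then nonincreasing. So for small $s>0$, the set $\{\tilde h-\underline h\ge s\}$ is an interval $[a',b']\subset(a,b)$. Choose $s<\zeta/2$ so small that $\Sigma_{a',b'}(\tilde h)\ge\Sigma_{a,b}(\tilde h)-\zeta/2$. This is possible because $\eta(u_{\tilde h})=0$ almost everywhere on $\{\tilde h=\underline h\}$. Follow $\underline h_w$ outside $[a',b']$. Inside, use the basic count with $\hat h=\tilde h-s$ and $\zeta''=s/2$. If $\zeta'<s/2$ is small enough, the resulting paths lie within $\zeta$ of $\tilde h$, and on $[a',b']$ they lie below $\tilde h-s/2\le h_w$. \qed

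\subsection{Proof of Proposition \ref{mainprop}(b)}\label{sec:converse}
Take $\ell=1$ and $0<\tau\le1$. The pair $(u_L^\tau,u_R^\tau)$ has the same $m$ as $(u_L,u_R)$, with $\theta$ replaced by $\tau\theta$. Its weights are thus the powers $Z_X^\tau$, and its constant is $\Lambda_\tau=\tau\theta\bar J(\tau)$. Let $\mu^{(\tau)}$ be its sharp shock measure at the origin. Define
\[
G_\tau(\xi)=\mathbb E^*_\xi\big[(Z_0(t)/Z_0(0))^\tau\big],
\]
where the expectation is over the process generated by $L^*$.

The operator $\psi\mapsto Z_0^{-\tau}L^*(\psi Z_0^\tau)$ is a bounded perturbation of $L^*$ on continuous functions. By the Feynman--Kac formula, its semigroup at time $t$ maps $1$ to $G_\tau$. Hence $G_\tau$ is continuous, and by Lemma \ref{adjoint},
\[
\mu^{(\tau)}P_t=e^{-\Lambda_\tau t}G_\tau\,\mu^{(\tau)} .
\]
Let $G_{1,n}$ be the conditional expectation of $G_1$ under $\mu_0$, given the sites in $(-n,n]$. Let $X_n$ be the point of $[-n,n]$ closest to $X$. Restricting \eqref{star} to these sites and using \eqref{RN}, we get, for every configuration,
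\[
G_{1,n}\le Ce^{(\Lambda+\delta)t}\sum_Xe^{-\gamma|X|}Z_{X_n}/Z_0 .
\]
Raise this to the power $\tau$, use subadditivity, and integrate against $\mu^{(\tau)}$. Each $(Z_{X_n}/Z_0)^\tau$ has integral $1$. Moreover $G_{1,n}\to G_1$ uniformly, and $G_\tau\le G_1^\tau$ by Jensen's inequality. Therefore
\[
e^{\Lambda_\tau t}=\int G_\tau\,d\mu^{(\tau)}\le C^\tau e^{\tau(\Lambda+\delta)t}\sum_Xe^{-\tau\gamma|X|}.
\]
Letting $t\to\infty$ gives $\theta\bar J(\tau)\le\theta\bar J(1)+\delta$. The case $\tau=0$ follows by continuity. \qed

\end{document}
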